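# The low Mach number limit of non-isentropic Euler and MHD flows on the torus: averaging for general data under arbitrarily weak random stirring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the low Mach number limit of the non-isentropic Euler and ideal MHD equations on $\mathbb T^2$ and $\mathbb T^3$ with large, ill-prepared data. Métivier and Schochet formally derived an averaged system in which every acoustic mode conserves its action and exerts a force on the incompressible flow. Its justification is obstructed by eigenvalue crossings and resonances along the unknown solution. We justify it for every datum with non-constant entropy, in the presence of an arbitrarily small, spatially smooth, white-in-time force. If the entropy is nowhere locally constant, the force may be confined to an arbitrarily small ball. No spectral hypothesis is imposed on the solution. For generic data the whole family converges in probability. Without any force, we prove convergence for a dense set of data on a data-dependent time interval.

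## 1. Introduction and results

### 1.1 The problem

Let $d\in\{2,3\}$, let $\mathbb T^d$ be a flat torus with normalized measure, and let $\gamma>1$. Write $D_t=\partial_t+u\cdot\nabla$ and $J=B\cdot\nabla B-\frac12\nabla|B|^2$. We consider

$$
\begin{gathered}
D_t\rho+\rho\operatorname{div}u=0,\qquad \rho D_tu+\varepsilon^{-2}\nabla p=J+\rho\dot W,\qquad p=\rho^\gamma e^S/\gamma,\\
D_tB=B\cdot\nabla u-B\operatorname{div}u,\qquad \operatorname{div}B=0,\qquad D_tS=0 .
\end{gathered}
$$

Here $W(t,x)$ is divergence free, continuous in $t$, and $W(0)=0$. The Euler equations are the case $B=0$. Set

$$\sigma=e^{S/\gamma},\qquad n=\rho\sigma=1+\varepsilon q,\qquad w=u-W,\qquad \beta=\sigma n^{\gamma-2}.$$

The system then makes sense for each path $W$:

$$
\begin{gathered}
D_tq+\varepsilon^{-1}n\operatorname{div}w=0,\qquad D_tw+\varepsilon^{-1}\beta\nabla q=J/\rho-u\cdot\nabla W,\\
D_tB=B\cdot\nabla u-B\operatorname{div}w,\qquad D_t\sigma=0 .
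\end{gathered}\tag{1}
$$

Let $L=L_\sigma=-\operatorname{div}(\sigma\nabla\,\cdot)$ act on functions of mean zero. Its eigenvalues are $0<\lambda_1\le\lambda_2\le\cdots$, with real orthonormal eigenfunctions $\phi_j$ and frequencies $\omega_j=\sqrt{\lambda_j}$. Decompose $nw+W$, which equals $u+O(\varepsilon)$, as

$$nw+W=v+\sigma\nabla\psi,\qquad \operatorname{div}v=0,\qquad \textstyle\int\psi=0 .$$

The *slow variables* are $Y^\varepsilon=(v,B,\sigma)$. The acoustic *amplitudes* and *actions* are

$$a_j=\langle q,\phi_j\rangle+i\omega_j\langle\psi,\phi_j\rangle,\qquad I_j^\varepsilon=|a_j|^2/(2\omega_j).$$

Formal averaging predicts that the actions tend to constants $I_j$, and that the slow variables solve

$$
\begin{gathered}
\sigma^{-1}\big(\partial_t(v-W)+v\cdot\nabla v\big)+\nabla\pi=B\cdot\nabla B+h\nabla\sigma,\\
\partial_tB+v\cdot\nabla B=B\cdot\nabla v,\qquad \partial_t\sigma+v\cdot\nabla\sigma=0,\qquad \operatorname{div}v=\operatorname{div}B=0,
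\end{gathered}\tag{2}
$$

closed by

$$h=\sum_{j\ge1}\frac{I_j}{2\omega_j(\sigma)}\,|\nabla\phi_j(\sigma)|^2.\tag{3}$$

### 1.2 Previous results

The term $h\nabla\sigma$ is absent in three well-understood cases.

- **Well-prepared data.** See Wang and Zhang [1] for MHD with a conducting wall.
- **Unbounded domains, where sound disperses.** See Métivier and Schochet [2] and Alazard [4] for Euler, and Jiang, Ju and Li [5] and Ju, Wang and Zhang [6] for MHD.
- **Constant entropy.** See Schochet [7], and Breit, Feireisl and Hofmanová [11] for viscous flow with noise.

For ill-prepared non-isentropic flow on the torus, the averaged equations were derived formally in [3, 8]. Métivier and Schochet [3] proved convergence for $d=1$, and generic convergence for certain finite-dimensional truncations. For $d\ge2$ the derivation requires control of crossings $\lambda_j=\lambda_{j+1}$ and resonances $\omega_i+\omega_j=\omega_k$ along the unknown limit. See [9] for a formal study of these, and [10] for an interpretation of the Euler case of (2)–(3) as a Takens limit system. The multidimensional limit is stated as an open problem, for Euler and for MHD, in [5, §1 and Remark 1.2]. I know of no earlier justification for $d\ge2$ that is free of spectral assumptions on the limit solution.

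### 1.3 Results

Fix an even integer $s\ge8$ and $M>1$. Write $\|\cdot\|_r$ for the $H^r$ norm. Let $\mathcal D$ be the set of data $U=(q_0,u_0,B_0,\sigma_0)$ with

$$\operatorname{div}B_0=0,\qquad \|(q_0,u_0,B_0)\|_s+\|\sigma_0\|_{s+1}<M,\qquad \min\sigma_0>1/M,$$

with the topology of this norm. Define $v_0$, $\psi_0$ and $I_j(U)$ by the formulas above with $\varepsilon=0$ and $W=0$.

**The noise.** Let $\Omega_0\subset\mathbb T^d$ be open and nonempty. Let $\mathcal V$ be the space of curls of potentials supported in $\Omega_0$, that is, the span of the fields $e\,\partial_\nu\chi-\nu\,\partial_e\chi$ with $\chi\in C_c^\infty(\Omega_0)$ and $e,\nu\in\mathbb R^d$. We take

$$W=\sum_k b_k(t)f_k(x),\qquad \operatorname{div}f_k=0,\qquad \sum_k\|f_k\|_{s+1}^2<\infty,$$

where the $b_k$ are independent Brownian motions. We assume that the closed span of the $f_k$ in $H^{s+1}$ contains $\mathcal V$. There is no lower bound on the size of the $f_k$.

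Call $\sigma_0$ *admissible* if $\nabla\sigma_0\neq0$ on a dense set, or if $\Omega_0=\mathbb T^d$ and $\sigma_0$ is not constant.

We drive (1) by the truncation $\widehat W=W\min(1,2M/\|W\|_{s+1})$. Proposition 4 then gives solutions on an interval $[0,T]$ with $T=T(M)$. They solve the untruncated problem up to the almost surely positive time

$$\tau=T\wedge\inf\{t:\|W(t)\|_{s+1}\ge M\}.$$

For weak noise, $\tau=T$ with probability close to one.

**Theorem 1 (all data).** *Let $U^\varepsilon\to U$ in $\mathcal D$, with $\sigma_0$ admissible.*

*(a) The laws of $(Y^\varepsilon,W)$ are tight in $C([0,T];H^{s-1})\times C([0,T];H^{s+1})$. Under every limit law as $\varepsilon\to0$, almost surely:*

- *all eigenvalues of $L_{\sigma(t)}$ are simple for every $t\in(0,\tau]$;*
- *for almost every $t\in(0,\tau]$, $\omega_i+\omega_j\neq\omega_k$ for all $i,j,k$;*
- *$Y$ solves (2)–(3) on $[0,\tau]$ with data $(v_0,B_0,\sigma_0)$ and time-independent $I_j\ge0$;*
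- *the sums of $I_j$ and of $I_j(U)$ over each eigenspace of $L_{\sigma_0}$ agree.*

*(b) Suppose $\lambda_j(\sigma_0)$ is simple. Then $\lambda_j(\sigma^\varepsilon(t))$ is simple on $[0,\tau]$ with probability tending to one, and $\sup_{[0,\tau]}|I_j^\varepsilon-I_j(U)|\to0$ in probability.*

Call $\sigma$ *$N$-simple* if $\lambda_1,\dots,\lambda_N$ are simple. Call it *$N$-nonresonant* if in addition $\omega_i+\omega_j\ne\omega_k$ for $i,j\le N$ and all $k$. Both conditions are open. A datum is *$N$-mode* if $\sigma_0$ is $N$-simple and $I_j(U)=0$ for $j>N$.

**Theorem 2 (convergence of the whole family).** *The following holds for a residual set of $U\in\mathcal D$, which includes all $N$-mode data with admissible $\sigma_0$. For every family $U^\varepsilon\to U$,*

$$\sup_{[0,\tau]}\|Y^\varepsilon-Y\|_{s-1}\to0\quad\text{in probability}.$$

*The limit $Y$ depends only on $(U,W)$ and solves (2)–(3) with $I_j=I_j(U)$. The same holds within the Euler data $\mathcal D\cap\{B_0=0\}$.*

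**Theorem 3 (no force).** *Let $W=0$. Let $U^\varepsilon\to U$, where $U$ is $N$-mode and $\sigma_0$ is $N$-nonresonant. For some $T_*(U)>0$, $Y^\varepsilon$ converges in $C([0,T_*];H^{s-1})$ to a solution of (2)–(3) with $I_j=I_j(U)$. As $N$ varies, such data are dense in $\mathcal D$ and in $\mathcal D\cap\{B_0=0\}$.*

Three things are not proved here: convergence for generic data on the fixed interval $[0,T]$ when $W=0$, uniqueness of the limit law for every datum, and the corresponding results with walls.

**Method.** The noise does not act on the acoustic modes, and it is too smooth for the radiation force to be removed by a Girsanov transformation. It only displaces the entropy. The proof has two main new steps.

1. With respect to localized volume-preserving displacements of $\sigma$, crossings have codimension two and resonances have codimension one (§4). This holds for all multiplicities, including points where first-order perturbation theory degenerates.
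2. Every limit path avoids sets of codimension two (§5). This uses only a bound on the drift, so it applies before the limit equation is known.

The use of noise to remove resonances is familiar from stochastic averaging [12]. The codimension-two principle goes back to von Neumann and Wigner; see [13] for a version that assumes first-order transversality.

## 2. Uniform bounds

In §§2–3, $W$ is a deterministic divergence-free path in $C_tH^{s+1}$ with $W(0)=0$ and $\|W\|_{s+1}\le2M$. The next proof adapts [2, 5]. The use of $B\cdot\nabla\sigma$ comes from [6].

**Proposition 4.** *There are $T,\varepsilon_0,C>0$, depending on $M$, such that for $\varepsilon\le\varepsilon_0$ and $U\in\mathcal D$, system (1) has a unique solution in $C([0,T];H^s)$, and $\|(q,w,B,\sigma)\|_s\le C$. The solution at time $t$ depends only on $W|_{[0,t]}$. For fixed $\varepsilon$ it depends continuously on $W$ in $C_tH^{s-1}$.*

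*Proof.* System (1) is symmetrizable hyperbolic with coefficients continuous in time. By the standard local theory [16], it suffices to prove an a priori bound for spatially smooth solutions.

The quantity $\theta=n^{-1}B\cdot\nabla\sigma$ satisfies $D_t\theta=0$. Suppose $\|(q,w,B,\sigma,\theta)\|_s\le K$ with $\varepsilon K$ small. Write $O(1)$ for numbers, or functions in $L^2$, bounded in terms of $K$ and $M$. Transport estimates give $\frac{d}{dt}\big(\|(\sigma,\theta)\|_s^2+\|B\|_0^2\big)=O(1)$.

Put $\mathcal A(q,w)=(n\operatorname{div}w,\beta\nabla q)$ and $(q_k,w_k)=\mathcal A^k(q,w)$. The operator $\mathcal A$ is skew-adjoint for the norm $\int q^2/n+|w|^2/\beta$. Since $D_tn$ and $D_t\beta$ are bounded in $H^{s-1}$, the commutator $[D_t,\mathcal A]$ is a first-order operator with coefficients bounded in $H^{s-1}$. Hence

$$\frac d{dt}\int q_k^2/n+|w_k|^2/\beta=O(1)\qquad(k<s).$$

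For the top order, set $c^2=n\beta$, $\mu=(\rho\beta)^{-1}$, and

$$\mathsf G=\Delta^{s/2-1}\nabla\operatorname{div},\qquad \mathsf C=\Delta^{s/2}-\mathsf G,\qquad Z=c^s\sigma\,\mathsf C(w/\sigma),\qquad B_s=\Delta^{s/2}B .$$

The operator $\mathsf C$ kills gradients, and

$$D_t(w/\sigma)+\varepsilon^{-1}n^{\gamma-2}\nabla q=J/n-\sigma^{-1}u\cdot\nabla W,\tag{4}$$

where the singular term is a gradient. Since $\operatorname{div}B=0$, we have $\mathsf GJ=-\nabla(B\cdot B_s)+O(1)$ and $\mathsf CJ=B\cdot\nabla B_s+O(1)$. Thus, up to $O(1)$,

$$
\begin{aligned}
(D_t+\varepsilon^{-1}\mathcal A)(q_s,w_s)&=\big(0,\,-c^s\rho^{-1}\nabla(B\cdot B_s)\big),\\
D_tZ&=c^s\rho^{-1}B\cdot\nabla B_s,\\
D_tB_s&=B\cdot\nabla\Delta^{s/2}w-B\operatorname{div}\Delta^{s/2}w .
\end{aligned}
$$

We also have

$$\operatorname{div}w_s=c^s\operatorname{div}\Delta^{s/2}w+O(1),\qquad B\cdot\nabla Z=c^sB\cdot\nabla\mathsf Cw+O(1).$$

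The first holds because at most $s-1$ derivatives fall on the coefficients in $w_s$. The second holds because $B\cdot\nabla\sigma=n\theta$ is bounded in $H^s$. Integrating by parts gives

$$\frac12\frac d{dt}\int\Big(\frac{q_s^2}n+\frac{|w_s|^2+|Z|^2}\beta+\mu c^{2s}|B_s|^2\Big)=\int\mu c^{2s}B_s\cdot(B\cdot\nabla)\mathsf Gw+O(1).$$

The last integral is $O(1)$: write $\mathsf Gw=\nabla g$ with $g$ bounded in $H^1$, and integrate this gradient by parts using $\operatorname{div}B_s=0$.

If $t$ and $\varepsilon$ are small in terms of $K$, all the quantities just estimated are bounded by $C(M)$. So are the $H^s$ norms of $n,\sigma,\beta$ and their reciprocals. Now $\operatorname{curl}(w_k/\beta)=0$ for $k\ge1$, and $\|\operatorname{curl}(w/\sigma)\|_{s-1}\le C(M)\|Z\|_0$. The div–curl estimate gives, for $r\geq 1$ and $k+r\le s$,

$$\|(q_k,w_k)\|_r\le C(M)\big(\|(q_{k+1},w_{k+1})\|_{r-1}+\|(q_k,w_k)\|_{r-1}+\|Z\|_0\big).$$

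Induction on $r$ bounds the full $H^s$ norm by a constant depending only on $M$. Taking $K$ larger than this constant closes the bootstrap. ∎

## 3. Deterministic averaging

### 3.1 Spectral facts

For positive $\sigma\in H^6$, $L_\sigma:H^7\to H^5$ is an isomorphism on functions of mean zero. Near a given $\sigma_*$, an eigenspace of $L_{\sigma_*}$ continues as the range of a smooth Riesz projector $P(\sigma)$. Apply $P(\sigma)$ to a fixed basis and orthonormalize. This gives smooth maps $\sigma\mapsto\varphi_a\in H^7$, which we call a *frame*. They satisfy

$$L\varphi_a=\sum_b\mathsf M_{ab}\varphi_b,\qquad \mathsf M_{ab}=\int\sigma\nabla\varphi_a\cdot\nabla\varphi_b .$$

By separability, countably many frames represent every eigenspace of every $L_\sigma$.

For a simple eigenvalue,

$$D\lambda_j[g]=\int g|\nabla\phi_j|^2,\qquad D\phi_j[g]=(L-\lambda_j)^{-1}(1-P)\operatorname{div}(g\nabla\phi_j).\tag{5}$$

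These are bounded maps $L^2\to\mathbb R$ and $L^2\to H^1$, continuous in $\sigma\in H^6$.

By unique continuation [17, §17.2], an eigenfunction cannot vanish on an open set. Since its eigenvalue is positive, its gradient is nonzero on a dense open set.

### 3.2 The unclosed limit

Let $m=nw$ and $\tilde u=m+W=v+\sigma\nabla\psi$. From (1),

$$\partial_tq+W\cdot\nabla q=\varepsilon^{-1}L\psi,\qquad \partial_tm+\varepsilon^{-1}\sigma\nabla q=R+O_{H^{s-1}}(\varepsilon),\tag{6}$$

$$R=-\operatorname{div}(\tilde u\otimes\tilde u)+W\operatorname{div}\tilde u-\tfrac{\gamma-1}2\sigma\nabla q^2+\sigma J .$$

The mean $\bar q$ of $q$ is constant in time. Put $\tilde q=q-\bar q$ and $X=(\tilde q,\psi)$. Then

$$\varepsilon\partial_t\tilde q=L\psi+O(\varepsilon),\qquad \varepsilon\partial_t\psi=-\tilde q+O(\varepsilon).\tag{7}$$

We have $v-W=(1+\sigma\nabla L^{-1}\operatorname{div})m$, and this operator kills $\sigma\nabla q$. Therefore

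$$(v-W,B,\sigma)\ \text{is bounded in }H^s\text{ and Lipschitz in time in }H^{s-1},\tag{8}$$

with constants depending only on $M$.

For the rest of §3, take a sequence $\varepsilon\to0$ with $U^\varepsilon\to U$, $W^\varepsilon\to W$ in $C_tH^{s+1}$, and $Y^\varepsilon\to Y$ in $C_tH^{s-1}$. We pass to subsequences freely. Let $h$ denote the weak-* limit of $\frac12|\nabla\psi^\varepsilon|^2$, and let

$$E^\varepsilon=\tfrac12\int\tilde q^2+\sigma|\nabla\psi|^2=\sum_j\omega_jI^\varepsilon_j .$$

**Lemma 5.** *$Y$ solves (2) with this $h$. Moreover $E^\varepsilon\to E$ uniformly, and $\dot E=-\int h\,v\cdot\nabla\sigma$.*

*Proof.* By (7), $X\rightharpoonup0$. The equations for $B$ and $\sigma$ are linear in $u$, so they pass to the limit. In (4), substitute $w/\sigma=(v-W)/\sigma+\nabla\psi+O(\varepsilon)$. Apart from gradients, the only term quadratic in $X$ is $\frac12\sigma\nabla|\nabla\psi|^2$. Its limit is $\nabla(\sigma h)-h\nabla\sigma$. This proves (2).

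Let $\Phi(n)=(n^\gamma-1-\gamma(n-1))/(\gamma(\gamma-1))$. The exact energy identity is

$$\frac d{dt}\int\tfrac12\rho|w|^2+\tfrac12|B|^2+\varepsilon^{-2}\Phi(n)=-\int W\cdot J-\int\rho w\cdot(u\cdot\nabla W).$$

The energy on the left equals $\frac12\int(|v-W|^2/\sigma+|B|^2)+\frac12\bar q^2+E^\varepsilon+O(\varepsilon)$. Hence $E^\varepsilon$ converges uniformly along a subsequence.

The part of the right side quadratic in $X$ is

$$\int W\cdot\big(-L\psi\,\nabla\psi+\tfrac12\sigma\nabla|\nabla\psi|^2\big).$$

By (7), $L\psi\,\nabla\psi=\varepsilon\partial_t(q\nabla\psi)+\frac12\nabla q^2+O(\varepsilon)$. So this integral tends weakly to $-\int hW\cdot\nabla\sigma$. Now subtract the energy identity of (2), in which $h$ contributes $\int h(v-W)\cdot\nabla\sigma$. ∎

### 3.3 The actions

**Lemma 6.** *Suppose that on a compact time interval $\sigma(t)$ is $N$-simple for every $t$ and $N$-nonresonant for almost every $t$. Then, along a subsequence, $I_j^\varepsilon\to I_j(t)$ uniformly there for $j\le N$. Put*

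$$E_N=E-\sum_{j\le N}\omega_jI_j\ge0,\qquad h_N=\sum_{j\le N}\frac{I_j}{2\omega_j}|\nabla\phi_j|^2 .$$

*Then, almost everywhere,*

$$|\dot I_j|\le C_jE_N,\qquad \|h-h_N\|_{L^1}\le CE_N,\qquad E_N\le C/\lambda_{N+1},$$

*where $C_j$ and $C$ do not depend on $N$.*

*Proof.* **Step 1: the equation for $I_j^\varepsilon$.** We use the eigenpairs of $L_{\sigma^\varepsilon(t)}$, with signs chosen so that they converge uniformly in $t$. Let $q_j=\langle q,\phi_j\rangle$ and $y_j=\langle m,\nabla\phi_j\rangle=\lambda_j\langle\psi,\phi_j\rangle$. Then $I^\varepsilon_j=\frac12(q_j^2/\omega_j+y_j^2/\omega_j^3)$. Differentiating with (6), the singular terms cancel:

$$
\begin{aligned}
\dot I^\varepsilon_j={}&\frac{q_j}{\omega_j}\langle\tilde q,W\cdot\nabla\phi_j+\dot\phi_j\rangle+\frac{y_j}{\omega_j^3}\Big(\langle R,\nabla\phi_j\rangle+\langle\sigma\nabla\psi,\nabla\dot\phi_j\rangle\Big)\\
&-\frac{\dot\omega_j}{2\omega_j^2}\Big(q_j^2+\frac{3y_j^2}{\omega_j^2}\Big)+O(\varepsilon).
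\end{aligned}\tag{9}
$$

Up to $O(\varepsilon)$, $\dot\phi_j$ and $\dot\omega_j$ are given by (5) with $g=-\tilde u\cdot\nabla\sigma$. Also

$$\langle R,\nabla\phi_j\rangle=\int\tilde u\otimes\tilde u:\nabla^2\phi_j-\tilde u\cdot\nabla(W\cdot\nabla\phi_j)-\tfrac{\gamma-1}2\lambda_jq^2\phi_j+\sigma J\cdot\nabla\phi_j .$$

Thus $\dot I_j^\varepsilon=\operatorname{Re}(\bar a_j\mathcal P_j(X))+O(\varepsilon)$, where $\mathcal P_j$ is a bounded polynomial of degree at most two on $L^2\times H^1$. Its coefficients depend only on $(Y^\varepsilon,W^\varepsilon,\bar q)$ and converge uniformly. In particular, the $I_j^\varepsilon$ are equi-Lipschitz on any compact interval where $\lambda_j(\sigma(t))$ is simple.

**Step 2: the coefficient of $|a_j|^2$ in (9) vanishes.** Put $X=(q_j\phi_j,\lambda_j^{-1}y_j\phi_j)$ and collect the quadratic terms. Define $\omega_j'$ by $2\omega_j\omega_j'=-\int(v\cdot\nabla\sigma)|\nabla\phi_j|^2$. We have

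$$\langle\phi_j,\dot\phi_j\rangle=\langle\phi_j,W\cdot\nabla\phi_j\rangle=0,\qquad 2\int\sigma\,v\otimes\nabla\phi_j:\nabla^2\phi_j=2\omega_j\omega_j' .$$

So the quadratic terms are

$$\frac{\omega_j'}{2\omega_j^2}\Big(\frac{y_j^2}{\omega_j^2}-q_j^2\Big)-(\gamma-1)\bar q\,\frac{q_jy_j}{\omega_j}.$$

This is a combination of $a_j^2$ and $\bar a_j^2$ only.

**Step 3: weak limits.** By (7), $\varepsilon\dot a_i=-i\omega_ia_i+O(\varepsilon)$. A monomial $\mathfrak m$ in the $a_i,\bar a_i$ with $i\le N$ therefore satisfies $\varepsilon\dot{\mathfrak m}=-i\varpi\mathfrak m+O(\varepsilon)$, where $\varpi$ is a signed sum of frequencies. Its weak limit vanishes almost everywhere on $\{\varpi\ne0\}$. By hypothesis, the only monomials of degree one to three that can survive are the $|a_i|^2$.

Write $X=X'+X''$, where $X'$ consists of the first $N$ modes. Let $\mathfrak m$ have degree one or two. By (7), both components of any weak limit of $\mathfrak mX$ lie in $\ker(L-\varpi^2)$. For almost every $t$, $\varpi^2\ne\lambda_k$ for all $k>N$. Hence $\mathfrak mX''\rightharpoonup0$.

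Now expand $\bar a_j\mathcal P_j(X'+X'')$. The terms without $X''$ contribute zero in the limit, by Step 2. So do the terms linear in $X''$. The terms quadratic in $X''$ are bounded by $C_j$ times the energy of $X''$, which tends to $E_N$. This proves the first estimate.

The same expansion of $\frac12|\nabla\psi|^2$ proves the second. The third follows from $\sum_j\lambda_j|a_j|^2\le C$, a consequence of Proposition 4. ∎

## 4. The geometry of crossings and resonances

Let $G:\mathcal O\to\mathbb R^r$ be smooth on an open set $\mathcal O\subset H^6$. For $\sigma\in\mathcal O\cap H^7$ and $\xi\in H^6$, write

$$g_\xi=-\xi\cdot\nabla\sigma,\qquad \mathcal L_\xi G(\sigma)=DG(\sigma)[g_\xi].$$

A *thin set of codimension $r$* is a set of the form

$$\{\sigma\in\mathcal O\cap H^7:\ G(\sigma)=0,\ \text{and }\xi\mapsto\mathcal L_\xi G(\sigma)\text{ maps }\mathcal V\text{ onto }\mathbb R^r\}.$$

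Let $\mathcal S$ be the set of positive $\sigma\in H^7$ for which $V_\sigma=\{x\in\Omega_0:\nabla\sigma(x)\ne0\}$ is nonempty.

**Proposition 7.**

*(a) The $\sigma\in\mathcal S$ with a multiple eigenvalue are covered by countably many thin sets of codimension two.*

*(b) The $\sigma\in\mathcal S$ with simple spectrum and a resonance $\omega_i+\omega_j=\omega_k$ are covered by countably many thin sets of codimension one.*

First variations alone do not prove this. For example, if $\sigma$ and $\phi_j$ depend on only one coordinate, then $\int g_\xi|\nabla\phi_j|^2=0$ for every $\xi\in\mathcal V$. We use further variations along rapidly oscillating shears.

### 4.1 Oscillating shears

Take orthonormal vectors $e,\nu$ and a smooth $\chi$ supported in a small ball in $V_\sigma$. As $\Lambda\to\infty$, the fields

$$\xi_\Lambda=\Lambda^{-1}(e\,\partial_\nu-\nu\,\partial_e)\big(\chi\sin(\Lambda\nu\cdot x)\big)\in\mathcal V$$

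satisfy, uniformly in $x$,

$$\xi_\Lambda=\chi e\cos(\Lambda\nu\cdot x)+O(\Lambda^{-1}),\qquad g_\Lambda:=g_{\xi_\Lambda}=\alpha\cos(\Lambda\nu\cdot x)+O(\Lambda^{-1}),$$

where $\alpha=-\chi\,e\cdot\nabla\sigma$. In this section a dot denotes the derivative in the direction $g_\Lambda$. The next lemma is the linearized laminate formula of homogenization theory.

**Lemma 8.** *For any frame, $\dot{\mathsf M}\to0$ and*

$$\nabla\dot\varphi_a=-\sigma^{-1}g_\Lambda(\nu\cdot\nabla\varphi_a)\,\nu+o_{L^2}(1).$$

*Proof.* We have $\dot P=\frac1{2\pi i}\oint(z-L)^{-1}L_{g_\Lambda}(z-L)^{-1}dz$, and $g_\Lambda\rightharpoonup0$ weak-* in $L^\infty$. So $\dot\varphi_a\to0$ weakly in $H^1$ and strongly in $L^2$, and $\dot{\mathsf M}\to0$. Differentiating $L\varphi_a=\sum_b\mathsf M_{ab}\varphi_b$ gives

$$\operatorname{div}(\sigma\nabla\dot\varphi_a+g_\Lambda\nabla\varphi_a)=o_{L^2}(1).$$

Let $\zeta=-\Lambda^{-1}\sigma^{-1}\alpha(\nu\cdot\nabla\varphi_a)\sin(\Lambda\nu\cdot x)$. Up to $O(\Lambda^{-1})$, the field $\sigma\nabla\zeta+g_\Lambda\nabla\varphi_a$ is $\cos(\Lambda\nu\cdot x)$ times a fixed $C^1$ field orthogonal to $\nu$. Its divergence is therefore $o(1)$ in $H^{-1}$. By ellipticity, $\nabla(\dot\varphi_a-\zeta)\to0$ in $L^2$. ∎

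Consider a frame, or the union of several frames. Let $A$ be a symmetric matrix, either constant or a smooth function of $\mathsf M$. Define

$$H=\sum_{a,b}A_{ab}\nabla\varphi_a\otimes\nabla\varphi_b,\qquad K^A_\xi=\int g_\xi\operatorname{tr}H,\qquad Q(\zeta,\xi)=\mathcal L_\zeta K^A_\xi .$$

For fixed $\xi$, $K_\xi^A$ is a smooth function of $\sigma\in H^6$.

**Lemma 9.** *Suppose that, at some $\sigma\in\mathcal S$, $K^A_\xi=0$ for all $\xi\in\mathcal V$ and the bilinear form $Q$ has finite rank on $\mathcal V$. Then $H(x)$ is a multiple of the identity for every $x\in V_\sigma$.*

*Proof.* The first hypothesis says that $(\operatorname{tr}H)\nabla\sigma$ is curl free in $\Omega_0$. Hence $\nabla\operatorname{tr}H=\vartheta\nabla\sigma$ on $V_\sigma$ for a continuous function $\vartheta$. Integration by parts gives

$$Q(\zeta,\xi)=\int g_\xi\,D(\operatorname{tr}H)[g_\zeta]+\int g_\zeta\;\xi\cdot\nabla\operatorname{tr}H .$$

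By Lemma 8, $\operatorname{tr}\dot H=-2\sigma^{-1}g_\Lambda H(\nu,\nu)+o_{L^2}(1)$. So $Q(\xi_\Lambda,\xi)\to0$ and $Q(\zeta,\xi_\Lambda)\to0$ for fixed $\xi,\zeta$, while

$$Q(\xi_\Lambda,\xi_\Lambda)\to-\tfrac12\int\alpha^2\big(2\sigma^{-1}H(\nu,\nu)+\vartheta\big).$$

A form of finite rank can be written as a finite sum $Q(\zeta,\xi)=\sum_iQ(\zeta,\xi_i')Q(\zeta_i',\xi)$. The last limit is therefore zero.

Since $\chi$ and $e\perp\nu$ are arbitrary, $H(\nu,\nu)=-\sigma\vartheta/2$ at each $x\in V_\sigma$ for every unit $\nu$ not parallel to $\nabla\sigma(x)$. By continuity it holds for all unit $\nu$. ∎

Fix a sequence $(\xi_k)$ that is dense in $\mathcal V$ for the $H^{s+1}$ norm.

### 4.2 Proof of Proposition 7(a)

Fix a frame with at least two elements, and a basis $(A_l)$ of the traceless symmetric matrices of that size. Let $\mathcal F$ be the countable family consisting of

- the functions $\operatorname{tr}(A_l\mathsf M)$,
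- the functions $K^{A_l}_{\xi_k}$,
- all $2\times2$ minors of the array $(K^{A_l}_{\xi_k})_{l,k}$.

Let $\sigma\in\mathcal S$ be a point where $\mathsf M$ is a multiple of the identity. It suffices to find $G_1,G_2\in\mathcal F$ that vanish at $\sigma$ and for which the forms $\xi\mapsto\mathcal L_\xi G_i(\sigma)$ are independent on $\mathcal V$.

Since the frame is orthonormal and $\mathsf M$ is scalar at $\sigma$, we have $\mathcal L_\xi\operatorname{tr}(A\mathsf M)=K^A_\xi$ there. Let $\varrho$ be the rank at $\sigma$ of the bilinear form $(A,\xi)\mapsto K^A_\xi$, for traceless $A$. If $\varrho\ge2$, two of the functions $\operatorname{tr}(A_l\mathsf M)$ will do.

Suppose $\varrho\le1$. Then $K^A_\xi=\operatorname{tr}(AA_*)\ell(\xi)$ for a symmetric matrix $A_*$ and a linear form $\ell$. Take orthonormal eigenvectors $y,y'$ of $A_*$, and set $A=y\otimes y'+y'\otimes y$. Then $A$ is traceless, $K^A_\xi=0$ for all $\xi$, and

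$$H(\nu,\nu)=2(\nu\cdot\nabla\phi)(\nu\cdot\nabla\phi')$$

for two eigenfunctions $\phi,\phi'$.

At some point of $V_\sigma$ both gradients are nonzero. There this quadratic form is nonzero but, since $d\ge2$, vanishes at some unit vector. So $H$ is not a multiple of the identity. By Lemma 9, $Q$ has infinite rank. By density, the forms $Q(\cdot,\xi_k)$ span an infinite-dimensional space.

If $\varrho=0$, all the $K^{A_l}_{\xi_k}$ vanish at $\sigma$. The span of their derivatives contains every $Q(\cdot,\xi_k)$, so two of them will do.

If $\varrho=1$, all the minors vanish at $\sigma$. Choose $A'\in\{A_l\}$ and $\xi'\in\{\xi_k\}$ with $K^{A'}_{\xi'}(\sigma)\ne0$. The function $K^A_{\xi_k}K^{A'}_{\xi'}-K^A_{\xi'}K^{A'}_{\xi_k}$ is a linear combination of minors. Its derivative at $\sigma$ is

$$K^{A'}_{\xi'}\,Q(\cdot,\xi_k)-K^{A'}_{\xi_k}\,Q(\cdot,\xi').$$

As $k$ varies, these forms span an infinite-dimensional space. So two of the minors will do. ∎

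### 4.3 Proof of Proposition 7(b)

Fix $i\le j<k$ and frames for these simple eigenvalues. Write $p_l=\nabla\phi_l$, and choose $A$ so that

$$H=\frac{p_i\otimes p_i}{2\omega_i}+\frac{p_j\otimes p_j}{2\omega_j}-\frac{p_k\otimes p_k}{2\omega_k}.$$

By (5), $\mathcal L_\xi(\omega_i+\omega_j-\omega_k)=K_\xi^A$. Put $\Theta=\sigma|p_i|^2$. Consider the countable family of scalar functions consisting of

- $\omega_i+\omega_j-\omega_k$ and the $K^A_{\xi_l}$,
- the components of the traceless part of $H(x)$,
- the components of $(\nabla\Theta\wedge p_i)(x)$,

where $x$ ranges over a countable dense set.

Suppose that $\sigma\in\mathcal S$ satisfies $\omega_i+\omega_j=\omega_k$ but lies in none of the thin sets defined by this family. Then *every member that vanishes at $\sigma$ has $\mathcal L_\xi$-derivative zero there, for all $\xi\in\mathcal V$.* We derive a contradiction by using this repeatedly.

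**Step 1: $H$ is scalar.** We get first $K^A_\xi=0$ for all $\xi$, and then $Q=0$. By Lemma 9, $H=\mu(x)\,\mathrm{Id}$ on $V_\sigma$.

**Step 2: $H=0$.** The traceless part of $H$ vanishes on $V_\sigma$, so that of $\dot H$ does too. By Lemma 8,

$$\dot H=-2\mu\sigma^{-1}g_\Lambda\,\nu\otimes\nu+o_{L^2}(1).$$

Hence $\mu\alpha=0$ for all choices of $\chi,e,\nu$, and $H=0$ on $V_\sigma$.

**Step 3: $\Theta$ is locally a function of $\phi_i$.** Testing $H=0$ on vectors orthogonal to $p_k$ gives $p_i\wedge p_k=0$. So on a small open subset of $V_\sigma$ where $p_i\ne0$, we have $\phi_k=F(\phi_i)$ with $F\in C^5$. The eigenvalue equations give

$$F''(\phi_i)\,\Theta=\lambda_i\phi_iF'(\phi_i)-\lambda_kF(\phi_i).$$

If $F''\equiv0$, then $F\equiv0$ because $\lambda_k\notin\{0,\lambda_i\}$. This contradicts unique continuation. So on a smaller open set $V'$, $\Theta$ is a function of $\phi_i$, and $\nabla\Theta\wedge p_i=0$.

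**Step 4: contradiction.** It follows that $\nabla\dot\Theta\wedge p_i+\nabla\Theta\wedge\dot p_i=0$ on $V'$. Take $\chi$ supported in $V'$. By Lemma 8, $\dot p_i$ is bounded in $L^2$ and

$$\dot\Theta=g_\Lambda\big(|p_i|^2-2(\nu\cdot p_i)^2\big)+o_{L^2}(1).$$

Multiply the identity by $\Lambda^{-1}\alpha\sin(\Lambda\nu\cdot x)$, integrate by parts, and let $\Lambda\to\infty$. Since $\chi$ is arbitrary,

$$(e\cdot\nabla\sigma)^2\big(|p_i|^2-2(\nu\cdot p_i)^2\big)\,\nu\wedge p_i=0\quad\text{on }V'$$

for all orthonormal $e,\nu$. At a point of $V'$, choose $\nu$ parallel to neither $p_i$ nor $\nabla\sigma$, with $2(\nu\cdot p_i)^2\ne|p_i|^2$. Then choose $e\perp\nu$ with $e\cdot\nabla\sigma\ne0$. The left side is nonzero, a contradiction. ∎

## 5. Stirred paths avoid thin sets

Now $W$ is the noise of §1.3. Let

$$\mathcal T=\{t\in(0,T]:\ \textstyle\sup_{[0,t]}\|W\|_{s+1}<2M\}.$$

**Proposition 10.** *Let $W$ be a Wiener process for a filtration $(\mathcal F_t)$. Let $\sigma$ and $v$ be adapted, with $\partial_t\sigma+v\cdot\nabla\sigma=0$. Assume that $\sigma$ and $v-\widehat W$ are bounded and Lipschitz in time in $H^7$, with deterministic constants. Let $\mathcal Z$ be a thin set of codimension $r$. Then almost surely:*

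- *if $r=1$, $\sigma(t)\notin\mathcal Z$ for almost every $t\in\mathcal T$;*
- *if $r=2$, $\sigma(t)\notin\mathcal Z$ for every $t\in\mathcal T$.*

*Proof.* We freeze coefficients over short intervals, as in [14]. One such step is too weak for $r=2$, so we chain three.

**Localization.** Let $G$ define $\mathcal Z$, and write $\ell_\sigma\xi=\mathcal L_\xi G(\sigma)$. For $\sigma\in\mathcal Z$, the matrix $\sum_k\ell_\sigma f_k\otimes\ell_\sigma f_k$ is positive definite, because the closed span of the $f_k$ contains $\mathcal V$.

Cover $\mathcal Z$ by countably many $H^7$-balls $\mathcal B$ such that on the double ball $2\mathcal B$ this matrix is uniformly positive and $DG$, $D^2G$ are bounded. It suffices to treat one ball. Put $\eta=1/64$. It also suffices to work on the event $\mathcal H$ that the $C^{1/2-\eta}_tH^7$ norm of $W$ is at most a fixed number.

While $\sigma(t)\in2\mathcal B$, put $z(t)=G(\sigma(t))$ and $\ell_t=\ell_{\sigma(t)}$. Then $\dot z=\ell_tv$, and $\ell_t$ is Lipschitz in $t$ as an operator on $H^6$. On any interval $[t_1,t_2]\subset\mathcal T$ where $\sigma\in2\mathcal B$,

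$$\dot z(t_2)=\dot z(t_1)+\ell_{t_1}\big(W(t_2)-W(t_1)\big)+O(t_2-t_1).\tag{10}$$

**A small-ball estimate.** Fix $t>0$ and a small $\kappa_0\in(0,t)$. Set $\kappa_{i+1}=\kappa_i^{4/3}$ for $i=0,1,2$, and $\delta=\kappa_3^{3/2}$. For a fixed $C_0$, let

$$\mathcal E_t=\mathcal H\cap\{t\in\mathcal T,\ \ \sigma\in2\mathcal B\text{ on }[t-\kappa_0,t],\ \ |z(t)|\le C_0\delta\}.$$

We claim that, uniformly in $t$,

$$\mathbb P(\mathcal E_t)\le C\delta^{35r/64}.\tag{11}$$

Define the predictors and Gaussian increments

$$z_i=z(t-\kappa_i)+\kappa_i\dot z(t-\kappa_i),\qquad \Gamma_i=\int_{t-\kappa_i}^{t-\kappa_{i+1}}(t-t')\,dW(t').$$

On $\mathcal E_t$, integrating (10) gives

$$|z_i|\le C\kappa_i^{3/2-\eta}\quad(i\le3),\qquad z_{i+1}=z_i+\ell_{t-\kappa_i}\Gamma_i+O(\kappa_i^2)\quad(i\le2).$$

Since $\kappa_i^2=\kappa_{i+1}^{3/2}$, the event $\mathcal E_t$ is contained in each of

$$\mathcal A_i=\{\sigma(t-\kappa_i)\in2\mathcal B,\ \ |z_i+\ell_{t-\kappa_i}\Gamma_i|\le C\kappa_{i+1}^{3/2-\eta}\},\qquad i=0,1,2.$$

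The event $\mathcal A_i$ is $\mathcal F_{t-\kappa_{i+1}}$-measurable. Condition on $\mathcal F_{t-\kappa_i}$, with $\sigma(t-\kappa_i)\in2\mathcal B$. Then $z_i$ is fixed, and $\ell_{t-\kappa_i}\Gamma_i$ is Gaussian in $\mathbb R^r$ with covariance at least $c\kappa_i^3\,\mathrm{Id}$. Successive conditioning gives

$$\mathbb P(\mathcal E_t)\le C\prod_{i=0}^2\Big(\frac{\kappa_{i+1}^{3/2-\eta}}{\kappa_i^{3/2}}\Big)^r\le C\Big(\frac{\kappa_3^{3/2-3\eta}}{\kappa_0^{3/2}}\Big)^r=C\delta^{r(1-27/64-2\eta)} .$$

This is (11).

**Conclusion.** Let $r=1$. Letting $\delta\to0$ shows that, for each fixed $t$, the event $\mathcal H\cap\{t\in\mathcal T,\ \sigma(t)\in\mathcal Z\cap\mathcal B\}$ is null. Fubini's theorem finishes this case.

Let $r=2$ and fix $t_0>0$. Suppose that $\mathcal H$ occurs and $\sigma(t_*)\in\mathcal Z\cap\mathcal B$ for some $t_*\in\mathcal T$ with $t_*\ge t_0$. For small $\delta$ and suitable $C_0$, the Lipschitz bounds show that $\mathcal E_t$ occurs at the last point $t\le t_*$ of the grid $\delta\mathbb Z$. By (11), this has probability at most $C\delta^{-1}\delta^{35/32}$, which tends to zero. ∎

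## 6. Proofs of the theorems

### Proof of Theorem 1

By (8), $Y^\varepsilon-(\widehat W,0,0)$ lies in a fixed compact subset of $C_tH^{s-1}$. This gives tightness.

Take a subsequence that converges in law. By Skorokhod's theorem, realize it as $(Y^\varepsilon,W^\varepsilon)\to(Y,W)$ almost surely. Since the solution map is continuous, $Y^\varepsilon$ still comes from the solution driven by $\widehat{W^\varepsilon}$. Thus §3 applies path by path.

The increments of $W^\varepsilon$ after time $t$ are independent of $(Y^\varepsilon,W^\varepsilon)|_{[0,t]}$. Independence passes to limits in law, so $W$ is a Wiener process for the filtration of $(Y,W)$. By (8) and Lemma 5, Proposition 10 applies.

The function $\sigma(t)$ is the composition of $\sigma_0$ with a diffeomorphism. Admissibility therefore gives $\sigma(t)\in\mathcal S$ for all $t$. By Propositions 7 and 10, almost surely the spectrum is simple for every $t\in\mathcal T$ and nonresonant for almost every $t\in\mathcal T$.

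Fix such a path. Lemma 6 applies for every $N$ on every compact interval in $\mathcal T$, and we take a diagonal subsequence. Letting $N\to\infty$ gives $\dot I_j=0$ for each $j$. It also gives (3), with the series converging in $L^1_x$.

It remains to identify the constants. Let $P$ be the Riesz projector that continues one eigenspace of $L_{\sigma_0}$. On a fixed neighbourhood of $t=0$, (7) shows that

$$\tfrac12\langle P\tilde q,\tilde q\rangle+\tfrac12\langle LP\psi,\psi\rangle$$

has a bounded time derivative, because the singular terms cancel. This quantity is $\sum\omega_jI_j^\varepsilon$, summed over the indices of that eigenspace. Let $\varepsilon\to0$ and then $t\to0$. This proves (a), since $(0,\tau]\subset\mathcal T$.

For (b), take $t'=T$ if $T\in\mathcal T$. Otherwise let $t'$ be the first time at which $\|W\|_{s+1}=3M/2$. In both cases

$$t'\in\mathcal T,\qquad \tau(W^\varepsilon)\le t'\ \text{ for small }\varepsilon.\tag{12}$$

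The eigenvalue $\lambda_j(\sigma(t))$ is simple on all of $[0,t']$. So the same is true of $\lambda_j(\sigma^\varepsilon(t))$ for small $\varepsilon$, and the $I_j^\varepsilon$ are equi-Lipschitz there. By the argument above, their only possible limit is $I_j(U)$. This gives almost sure convergence in the Skorokhod representation. Every sequence $\varepsilon\to0$ has such a subsequence, so (b) follows. ∎

### Uniqueness and density

**Lemma 11.** *Fix $W$, the initial data, and constants $I_j$ that vanish for $j>N$. On a given interval there is at most one solution of (2)–(3) that satisfies (8) and stays $N$-simple.*

*Proof.* Suppose two solutions $Y,Y'$ agree at time $t_0$, and write $\delta$ for their difference. Near $t_0$, both $\sigma$ and $\sigma'$ lie in a small $H^6$-ball of $N$-simple functions. By (5), $\|\delta h\|_0\le C\|\delta\sigma\|_0$. Hence

$$\Big|\int\delta v\cdot\delta(h\nabla\sigma)\Big|=\Big|\int\delta h\,\delta v\cdot\nabla\sigma-\delta\sigma\,\delta v\cdot\nabla h'\Big|\le C\|\delta v\|_0\|\delta\sigma\|_0 .$$

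Differentiate $\int|\delta v|^2/\sigma+|\delta B|^2+|\delta\sigma|^2$. The pressure drops out, and the terms $B\cdot\nabla\delta B$ and $B\cdot\nabla\delta v$ cancel. All other terms are bounded by $C\|\delta Y\|_0^2$, using (8). By Gronwall's inequality the solutions agree shortly after $t_0$, and hence on the whole interval. ∎

**Lemma 12.** *Consider the data that are $N$-mode for some $N$ and whose $\sigma_0$ is admissible, with simple and nonresonant spectrum. They are dense in $\mathcal D$ and in $\mathcal D\cap\{B_0=0\}$.*

*Proof.* A thin set lies in the regular part of the zero set of a smooth function. It is therefore nowhere dense in the Baire space of positive $C^\infty$ functions. So is the set of functions that are constant on a given ball. By Proposition 7, smooth admissible $\sigma_0$ with simple nonresonant spectrum are dense.

For such a $\sigma_0$, write $u_0=v_0+\sigma_0\nabla\psi_0$. The eigenfunction expansions of $q_0-\bar q_0$ and $\psi_0$ converge in $H^s$ and $H^{s+1}$ respectively. Truncate them. ∎

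### Proof of Theorem 2

On the original probability space, put

$$\mathsf d(Y,Y')=\mathbb E\Big[1\wedge\sup_{[0,\tau]}\|Y-Y'\|_{s-1}\Big].$$

This is a complete metric on continuous processes stopped at $\tau$. Define

$$\operatorname{osc}(U)=\lim_{r\downarrow0}\ \sup\big\{\mathsf d\big(Y^{\varepsilon'}(U'),Y^{\varepsilon''}(U'')\big):\ \varepsilon',\varepsilon''<r,\ \ \|U'-U\|<r,\ \ \|U''-U\|<r\big\}.$$

This function is upper semicontinuous, so its zero set is a $G_\delta$.

Let $U$ be $N$-mode with admissible $\sigma_0$. Following Gyöngy and Krylov [15], take two sequences of solutions driven by the same $W$, with Mach numbers tending to zero and data tending to $U$. Extract a joint limit in law and use a Skorokhod representation.

By the proof of Theorem 1, both limits are $N$-simple on the interval $[0,t']$ of (12). Both solve (2)–(3) there, with the same $W$ and with $I_j=I_j(U)$. By Lemma 11 they coincide. Hence $\operatorname{osc}(U)=0$.

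By Lemma 12, $\{\operatorname{osc}=0\}$ is a dense $G_\delta$. The data with admissible $\sigma_0$ and simple spectrum also form a dense $G_\delta$. Let $U$ lie in the intersection, or be an admissible $N$-mode datum. Then $Y^\varepsilon(U^\varepsilon)$ is Cauchy for $\mathsf d$, and its limit does not depend on the family $U^\varepsilon\to U$. Theorem 1 identifies the limit. The same argument applies within $\{B_0=0\}$. ∎

### Proof of Theorem 3

Being $N$-nonresonant is an open condition. By (8), there is $T_*>0$ such that every limit $\sigma(t)$ is $N$-nonresonant on $[0,T_*]$. By (5), $\sum_{j\le N}I_j\dot\omega_j=-\int h_N\,v\cdot\nabla\sigma$. Lemmas 5 and 6 then give

$$\dot E_N=-\int(h-h_N)\,v\cdot\nabla\sigma-\sum_{j\le N}\omega_j\dot I_j\le C_NE_N .$$

Since $E_N\ge0$ and $E_N(0)=0$, we get $E_N\equiv0$. By Lemma 6, the $I_j$ are constant and $h=h_N$. By Lemma 11 the limit is unique, so the whole family converges. The density statement is Lemma 12. ∎

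**Remark.** The radiation force cannot in general be absorbed into the pressure. For one-mode data with $I_1>0$, the matrix $H=\nabla\phi_1\otimes\nabla\phi_1$ has rank one on a dense set. By Lemma 9, the $\sigma_0\in\mathcal S$ for which $h\nabla\sigma_0$ is a gradient lie in countably many thin sets. For every other $\sigma_0\in\mathcal S$, the limit does not solve the usual inhomogeneous incompressible equations.
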